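\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbf K}
\newcommand{\Fb}{\overline F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\fM}{\mathfrak M}

\begin{document}

\title[Holomorphic maps of corank one]{Holomorphic maps of corank one to affine varieties of logarithmic general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\setminus D$ be a smooth affine variety of dimension $n$ and of logarithmic general type. We prove that all holomorphic maps of maximal rank from $\C^{n-1}$ to $X\setminus D$ take their values in one proper algebraic subset. Meromorphic maps of maximal rank from $\C^{n-1}$ to $X$ which leave this subset satisfy a second main theorem with truncation at level one. In particular, this holds for every simple normal crossing divisor of degree at least $n+2$ in $\PP^n$, and this degree is optimal.
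\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\ge2$, and let $D\subset X$ be a simple normal crossing divisor with $K_X+D$ big. The logarithmic Green--Griffiths--Lang conjecture predicts that the entire curves of $X\setminus D$ lie in a proper algebraic subset. The same question can be asked for maps of maximal rank defined on $\C^p$, and it becomes harder as $p$ decreases. For $p=n$ there are no such maps, by the work of Carlson and Griffiths \cite{CG} and of Sakai \cite{Sak}.

For $p<n$, the main tool is the theory of jet differentials. Diverio \cite{Div} constructed negatively twisted jet differentials on every smooth projective hypersurface of high degree, and on its complement. Demailly \cite{Dem} then obtained them on every variety of general type; see \cite{CDDR} for the logarithmic case. They provide differential equations, and the problem is to pass from these to an algebraic equation. For \emph{generic} hypersurfaces one can do so by varying the hypersurface \cite{DMR,Bro,BD,BK}. In large dimension, Guo, Hou and Xie have recently reached the optimal degrees in Kobayashi's conjecture for almost every hypersurface \cite{GHX1}.

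Much less is known for a \emph{given} pair $(X,D)$. Jet differentials alone cannot suffice, since their base locus may dominate $X$ \cite{DR}. The known results require either some additional structure, such as enough logarithmic one-forms \cite{NWY}, or that $X$ be a surface. McQuillan \cite{McQ} treated surfaces with $c_1^2>c_2$. Guo, Hou and Xie \cite{GHX2} have now proved the conjecture for all logarithmic surfaces of general type, together with a truncated second main theorem; a sharp form of the latter is announced in \cite{SMT}. They study the dynamics of a singular foliation, and they use \cite{OAI} for the algebraic curves. To our knowledge, in dimension $n\ge3$ no case $p<n$ was known, even for the complement of an arbitrary smooth hypersurface of degree $n+2$ in $\PP^n$.

In this paper we settle the case $p=n-1$ for affine varieties of any dimension. Fix a very ample divisor $A$ on $X$. For a meromorphic map $f\colon\C^{n-1}\dashrightarrow X$, let $T_f(r)$ be its characteristic function with respect to $A$, and let $N^{(1)}_f(r,D)$ be the counting function of the reduced divisor $f^{-1}(D)$. We say that $f$ has \emph{maximal rank} if its differential is injective at some point.

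\begin{theorem}\label{main}
Suppose that $X\setminus D$ is affine and that $K_X+D$ is big. Then there exist a proper algebraic subset $\Sigma\subset X$ containing $D$ and a constant $C>0$ with the following properties.
\begin{itemize}
\item[(i)] Every meromorphic map $f\colon\C^{n-1}\dashrightarrow X$ of maximal rank whose image is not contained in $\Sigma$ satisfies
$$
T_f(r)\le C\,N^{(1)}_f(r,D)+O(\log r)
$$
for all $r$ outside a set of finite measure.
\item[(ii)] Every holomorphic map $\C^{n-1}\to X\setminus D$ of maximal rank has its image in $\Sigma$.
\end{itemize}
\end{theorem}

Since the complement of a hypersurface of projective space is affine, we get the following.

\begin{theorem}\label{proj}
Conclusions {\rm(i)} and {\rm(ii)} hold for every simple normal crossing divisor $D\subset\PP^n$ of degree at least $n+2$, and in particular for every smooth hypersurface of such a degree.
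\end{theorem}

The degree cannot be lowered, because $(\C^*)^n$ has Zariski dense analytic subgroups of dimension $n-1$. For $n=2$ we recover the algebraic degeneracy of entire curves in affine surfaces of logarithmic general type, independently of \cite{GHX2} and \cite{OAI}.

Let us also say what we do not prove. We obtain nothing about general entire curves when $n\ge3$. We do not treat the compact case $D=0$. Our constant $C$ is ineffective, whereas the conjectures of Griffiths and Vojta predict a precise inequality.

The proof is by contradiction, and has three steps. First, one jet differential is enough to show that the germs of the hypersurface $f(\C^{n-1})$ are parametrized by an algebraic variety $Z$. Next, we expand a positive proportion of \emph{all} jet differentials in the normal direction. Their leading terms show that the conormal line of the hypersurface is at least as positive as a multiple of $A-L$, where $L$ is an ample divisor on a model of $Z$ whose characteristic function is negligible. Finally, Bogomolov's theorem on line bundles of one-forms is used twice. It implies a Siegel lemma over the function field of $Z$, which gives an algebraic curve through $f(z)$ that moves slowly with $z$. On this family of curves, its proof gives a contradiction.

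Several ingredients are adapted from earlier work. Lemma \ref{dem} is a variant of Demailly's theorem, with a proof in the spirit of Cadorel \cite{Cad}. Our use of heights follows \cite{Gub,BH}. The proof of Siegel's lemma follows Zhang \cite{Zha} and Yuan \cite{Yua}, and the construction of the auxiliary curve starts from Philippon's method \cite{Phi}. The device of allowing a pole of very small order along a curve of large degree comes from Miyaoka \cite{Miy}.

\section{Notations and preliminary material}

We put $p=n-1$ and $U=X\setminus D$. Divisors may have rational coefficients, and we omit pull-backs from the notation.

\subsection{Logarithmic jet differentials}

Let $\cJ_{k,m}$ be the Green--Griffiths bundle of logarithmic jet differentials of order $k$ and weighted degree $m$ on $(X,D)$, and let $\varrho_m$ be its rank. It has a filtration with graded bundle
$$
\bigoplus_{\ell_1+2\ell_2+\dots+k\ell_k=m}S^{\ell_1}\Omega_X(\log D)\otimes\dots\otimes S^{\ell_k}\Omega_X(\log D),
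$$
see \cite[\S4.2]{Div}.

\begin{lemma}\label{dem}
There is $c_0>0$ with the following property. For $k$ large, and then for $m$ large and divisible enough, there is an integer $\tau\ge c_0\,m(\log k)/k$ such that the global sections of $\cJ_{k,m}(-\tau A)$ generate a subsheaf of rank at least $c_0\varrho_m$.
\end{lemma}

\begin{proof}
We may compute on a smooth modification of $X$ on which the pull-back of $\Omega_X(\log D)$ has a full flag, with quotients $L_1,\dots,L_n$. Write $\sum L_i=A'+\varepsilon A+N'$ with $A'$ ample, $N'$ effective and $\varepsilon>0$. Put
$$
\delta=\frac m{nk}\Bigl(1+\frac12+\dots+\frac1k\Bigr),\qquad\tau=\varepsilon\delta .
$$
Then $\cJ_{k,m}(-\tau A-\delta N')$ has a filtration with quotients
$$
\delta A'+\sum_i(d_i-\delta)L_i,\qquad d_i=\sum_je_{ij},
$$
indexed by the families of nonnegative integers $(e_{ij})$ with $\sum je_{ij}=m$.

As $m\to\infty$, the vector $(je_{ij}/m)$ becomes uniformly distributed on the simplex with $nk$ vertices. This is the law of $(Y_{ij}/\sum Y_{ij})$, where the $Y_{ij}$ are independent standard exponential variables. Since $\sum_jY_{ij}/j$ has bounded variance, the limit law of $d_i/\delta$ concentrates at $1$ as $k\to\infty$. Its moment of order $2n$ stays bounded, by Minkowski's inequality.

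If all the $d_i/\delta$ are close to $1$, the corresponding quotient has $h^1=0$ and $h^0\ge c\delta^n$. In all cases $h^0$ and $h^1$ are $O((\delta+\sum d_i)^n)$. Since $h^0-h^1$ is superadditive, our bundle has at least $c'\varrho_m\delta^n$ independent sections, with $c'>0$ independent of $k$. If they generate a subsheaf of rank $\varrho'$, the induced filtration on this subsheaf has $\varrho'$ nonzero quotients. By the Cauchy--Schwarz inequality it has $O(\delta^n\sqrt{\varrho'\varrho_m})$ sections. Hence $\varrho'/\varrho_m$ is bounded below.
\end{proof}

\subsection{The height function attached to a counterexample}

\emph{From now on we suppose that Theorem \ref{main}\,{\rm(i)} is false.} Consider the pairs $\iota=(\Sigma,\varepsilon)$, where $\Sigma\supset D$ is a proper algebraic subset and $\varepsilon>0$. For each of them there is a map $f_\iota$ of maximal rank, with image not contained in $\Sigma$, such that $T_{f_\iota}(r)/\log r\to\infty$ and such that
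$$
N^{(1)}_{f_\iota}(r,D)\le\varepsilon\,T_{f_\iota}(r)
$$
on a set of radii of infinite measure. Choose an ultrafilter on the radii which contains this set and the complement of every set of finite measure. Choose also an ultrafilter on the pairs $\iota$ along which $\varepsilon\to0$ and $\Sigma$ eventually contains any given proper algebraic subset. The limits below are taken along these ultrafilters.

The maps $f_\iota$ embed $\C(X)$ in the ultrapower of the field of meromorphic functions on $\C^p$. Let $\K$ be the subfield generated by the elements of $\C(X)$ and all their partial derivatives. We write $f$ for the resulting $\K$-point of $X$.

Let $F\subset\K$ be finitely generated over $\C$, and let $Z$ be a projective model of $F$. For almost all $\iota$ we get a meromorphic map $g_\iota\colon\C^p\dashrightarrow Z$. Given a proper algebraic subset of $Z$, almost no $g_\iota$ has its image in it. For a line bundle $L$ on $Z$, set
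$$
h(L)=\lim_\iota\,\lim_r\frac{T_{g_\iota,L}(r)}{T_{f_\iota}(r)}.
$$
This is finite by the lemma on the logarithmic derivative; we refer to \cite{NW} for Nevanlinna theory in several variables. The function $h$ is linear and invariant under pull-back, and $h(A)=1$. By the first main theorem it is nonnegative on effective divisors. It therefore depends only on numerical classes, and
$$
h\ge0\quad\text{on pseudoeffective classes.}
$$
A point $a\in\PP^l(F)$ is a morphism from some model of $F$ to $\PP^l$, and we put $\hgt(a)=h(a^*\cO(1))$.

\begin{lemma}\label{taut}
Let $M$ be a line bundle on $X$, and let $Q_0,\dots,Q_l$ be global logarithmic differential operators with values in $M$, acting on germs of maps $\C^p\to X$. Thus, locally, they are polynomials with regular coefficients in the partial derivatives of regular functions and of the logarithms of the local equations of the components of $D$. If the $Q_i(f)$ are not all zero, then
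$$
\hgt\bigl(Q_0(f):\dots:Q_l(f)\bigr)\le h(M).
$$
\end{lemma}

\begin{proof}
The poles of the $Q_i(f_\iota)$ are bounded by a fixed multiple of the reduced divisor $f_\iota^{-1}(D)$. By the lemma on the logarithmic derivative, the mean of $\log^+\|Q_i(f_\iota)\|$ on the sphere of radius $r$ is $o(T_{f_\iota}(r))$ outside a set of finite measure. Now apply Jensen's formula.
\end{proof}

\subsection{Heights over the algebraic closure}

By an \emph{alteration} of $Z$ we mean a smooth projective model $W\to Z$ of a finite extension of $F$ inside $\Fb$. If $L$ is a line bundle on $W$, we make $W\to Z$ finite and flat by modifications, and we put $h(L)=h(\operatorname{Norm}L)/\deg(W/Z)$. The properties of $h$ listed above remain true.

A \emph{vector bundle over $\Fb$} is a vector bundle $\cV$ on some alteration, up to pull-back. Its degree is $\deg\cV=h(\det\cV)$ and its slope is $\mu(\cV)=\deg\cV/\rank\cV$. Every $\Fb$-subspace of its generic fiber comes from a subbundle on a higher alteration, and so has a degree.

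The height of a nonzero form with coefficients in $\Fb$ is the height of its vector of coefficients. The height of a subvariety $Y\subset\PP^l_{\Fb}$ of dimension $e$ is the height of its Chow form. Equivalently, it is $h(\pi_*(\cO(1)^{e+1}))$ for a flat model $\pi$ of $Y$. It is nonnegative, and it is zero if $Y$ is defined over $\C$. If a form $s$ does not vanish on $Y$, each component $Y'$ of $Y\cap\{s=0\}$ satisfies B\'ezout's inequality
\begin{equation}\label{bezout}
\hgt(Y')\le\deg(s)\hgt(Y)+\hgt(s)\deg(Y).
\end{equation}

\subsection{Four results from algebraic geometry}

\begin{theorem}[Siu, Trapani; {\cite[2.2.15]{Laz}}]\label{siu}
Let $P$ and $Q$ be nef divisors on a projective variety of dimension $d$. If $P^d>d\,P^{d-1}\cdot Q$, then $P-Q$ is big.
\end{theorem}

\begin{theorem}[Bogomolov, Sommese; {\cite[6.9]{EV}}]\label{bs}
Let $\Delta$ be a simple normal crossing divisor on a smooth projective surface $S$. Then no invertible subsheaf of $\Omega_S(\log\Delta)$ is big.
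\end{theorem}

\begin{theorem}[{\cite[Corollaire 3]{CP}}]\label{cp}
Let $Y\subset\PP^l$ be an irreducible component, of dimension $e$, of the zero set of some forms of degree at most $\delta$. For $\nu>l\delta$, the forms of degree $\nu$ restrict on $Y$ to a space of dimension at least $\binom{\nu-l\delta+e}{e}\deg Y$.
\end{theorem}

We write $\mathcal I(\Delta)$ for the multiplier ideal of an effective divisor $\Delta$.

\begin{theorem}[{\cite{BP}, \cite[Theorem 21.1]{HPS}}]\label{pos}
Let $W$ and $W'$ be smooth projective varieties. Let $\Delta$ be an effective divisor on $W\times W'$, and let $\cL$ be a line bundle with $\cL-\Delta$ semiample. Then every torsion free quotient of the direct image of $K_W\otimes\cL\otimes\mathcal I(\Delta)$ on $W'$ has pseudoeffective determinant.
\end{theorem}

\section{Positivity of the conormal direction}

\subsection{The field of definition of the image}

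Since the maps $f_\iota$ have rank $p$, there is a transcendence basis $x_1,\dots,x_p,y$ of $\C(X)$ such that $\det(\partial x_a/\partial z_b)\ne0$ in $\K$. So there are derivations $\partial/\partial x_a$ of $\K$ which are linear combinations of the $\partial/\partial z_b$. The germ $Y$ of the image of $f$ at its generic point is the graph of
$$
\psi(\xi)=\sum_{|\beta|\ge1}\frac1{\beta!}\frac{\partial^\beta y}{\partial x^\beta}\,\xi^\beta\in\K[[\xi_1,\dots,\xi_p]].
$$
We denote by $\psi_i$ the homogeneous part of degree $i$ of $\psi$.

Fix $k$, and let $R$ be the generic fiber of the algebra $\bigoplus_m\cJ_{k,m}$. For $g\in\C(X)$ and $j\le k$, let $g_j\in R$ be the $j$-th Taylor coefficient of $g$ along a $k$-jet of curve. Then $R=\C(X)[x_{a,j},y_j]$, where $1\le a\le p$ and $1\le j\le k$. Put $x(t)=(\sum_jx_{a,j}t^j)_a$. Restriction to the jets contained in $Y$ is the homomorphism
$$
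R\longrightarrow\K[x_{a,j}],\qquad y_j\longmapsto[t^j]\,\psi(x(t)).
$$
These jets are also the jets of the curves $t\mapsto f(z+\sum_j\gamma_jt^j)$. This gives a graded isomorphism
\begin{equation}\label{param}
\K[x_{a,j}]\simeq\K[\gamma_{a,j}].
\end{equation}
In the variables $\gamma$, the coefficients of the restriction of a global section of $\cJ_{k,m}\otimes M$ are of the form $Q(f)$, with $Q$ as in Lemma \ref{taut}.

\begin{lemma}\label{finite}
Let $F_i$ be the field generated over $\C(X)$ by the coefficients of $\psi_1,\dots,\psi_i$. There is $\kappa\ge1$ such that $F_\kappa$ contains all the coefficients of $\psi$.
\end{lemma}

\begin{proof}
By Lemma \ref{dem} there is a nonzero section of some $\cJ_{k,m}(-\tau A)$ with $\tau>0$. By Lemma \ref{taut} its restriction to $Y$ is zero. Choose a nonzero element of the kernel of the restriction which involves no $y_j$ with $j>\kappa$, with $\kappa$ minimal. Then $\kappa\ge1$. Regard this element as a polynomial in $y_\kappa$. Its nonzero coefficients have nonzero restrictions, which lie in $F_{\kappa-1}[x_{a,j}]$.

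Give general complex values to the $x_{a,j}$, and put $\xi=(x_{a,1})_a$. The restriction of $y_\kappa$ becomes $\psi_\kappa(\xi)$ plus an element of $F_{\kappa-1}$. So $\psi_\kappa(\xi)$ is algebraic over $F_{\kappa-1}$ for general $\xi\in\C^p$, and $F_\kappa$ is algebraic over $F_{\kappa-1}$. The derivations $\partial/\partial x_a$ map $F_{\kappa-1}$ into $F_\kappa$. They therefore map $F_\kappa$ into itself.
\end{proof}

From now on $F=F_\kappa$. We fix a smooth projective model $Z\to X$ of $F$, of dimension $N\ge n$, and an ample divisor $H$ on $Z$. The rational one-form
$$
\theta=dy-\sum_a\frac{\partial y}{\partial x_a}\,dx_a
$$
on $Z$ is nonzero, and $g_\iota^*\theta=0$ for almost all $\iota$. The rest of this section proves the following.

\begin{proposition}\label{conormal}
There is $c_1>0$ with the following property. For every $\varepsilon>0$ there are a smooth modification $Z'$ of $Z$, a simple normal crossing divisor $\Delta\subset Z'$, an ample divisor $L$ on $Z'$ with $h(L)<\varepsilon$, and rational numbers $b,b'>0$, such that:
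\begin{itemize}
\item[(a)] $bE+L-A$ is big, where $E\subset\Omega_{Z'}(\log\Delta)$ is the saturated invertible subsheaf spanned by $\theta$;
\item[(b)] $L+b'A-c_1H$ is big.
\end{itemize}
\end{proposition}

\subsection{Extension of jets to non-archimedean discs}

Embed $U$ as a closed subvariety of an affine space with coordinates $u_a$. Let its ideal $I$ be generated by polynomials $\phi_i$ of degree at most $e$, with $e\ge2$. Since $U$ is smooth, the surjection $\C[u]/I^2\to\C[u]/I$ has a section. So there is a polynomial self-map $\Psi$ of the affine space with
$$
\Psi(u)-u=\sum\alpha_i\phi_i,\qquad\phi_l\circ\Psi=\sum\alpha_{lij}\phi_i\phi_j .
$$
Let $e'$ bound the degrees of all the polynomials $\alpha$. Consider the finite set
$$
\fM=\bigl\{u_{a,j},\ u_{a,j}\,u_{b,i}^{\,e+e'}\ :\ k/e<j\le k,\ 0\le i\le k\bigr\}\subset R .
$$
Each of its elements is homogeneous of some weight $w>k/e$, and is a global section of $\cJ_{k,w}(e''D)$ with $e''$ independent of $k$.

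\begin{lemma}\label{disc}
Let $\Bbbk\supset\C$ be a complete non-archimedean field whose absolute value is trivial on $\C$.
\begin{itemize}
\item[(i)] The algebra $R$ is finite over $\C(X)[\fM]$.
\item[(ii)] A $k$-jet of curve in $U_\Bbbk$ at which all the elements of $\fM$ have absolute value at most $1$ extends to an analytic map from the open unit disc to $U_\Bbbk$.
\item[(iii)] If $\Phi$ is an analytic map from the open unit disc to $U_\Bbbk$ and $P\in H^0(X,\cJ_{k,m})$, then $|P(\Phi)(0)|\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
Represent a jet by a vector $q(t)$ of polynomials of degree at most $k$, so that $\phi_i(q)\equiv0\bmod t^{k+1}$. Call a coefficient of $q$ \emph{high} if its order exceeds $k/e$.

(i) If $\fM$ vanishes at the jet, then all the high coefficients vanish. So $\phi_i(q)$ has degree at most $k$, and is therefore zero. A variety of logarithmic general type has no nonconstant polynomial curve through its generic point. Hence $\fM$ has no nontrivial zero over an algebraic closure of $\C(X)$, and (i) follows.

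(ii) Let $M$ be the largest of $1$ and the absolute values of the coefficients of $q$. The high coefficients have absolute value at most $M^{-e-e'}$. Every term of degree greater than $k$ in the expansion of $\phi_i(q)$ involves one of them. So, for the Gauss norm of any radius $r<1$, we have $\max\|\phi_i(q)\|<M^{-e'}$.

If this maximum is $\epsilon$, replacing $q$ by $\Psi(q)$ changes $q$ by at most $M^{e'}\epsilon$ and replaces $\epsilon$ by at most $M^{e'}\epsilon^2$. It does not change the $k$-jet. The iterates converge to the required disc.

(iii) The Gauss norm of radius $r<1$ has a center on $X$. Near this center, $P$ is a polynomial of weight $m$, with regular coefficients, in derivatives $g^{(j)}$ and $(\log g)^{(j)}$ of regular functions $g$. Along $\Phi$ these have Gauss norm at most $r^{-j}$. Hence the analytic function $P(\Phi)$ has Gauss norm at most $r^{-m}$. Let $r\to1$.
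\end{proof}

\subsection{Construction of the divisor $L$}

Let $G=F[x_{a,j}]$ be the graded algebra of functions on the $k$-jets contained in $Y$. By Lemma \ref{disc}\,(i) it is finite over $F[\fM]$. Choose a sufficiently divisible integer $m_0$, and raise each element of $\fM$ to the power which has weight $m_0$. These powers define a finite morphism from $\operatorname{Proj}G$, which has dimension $pk-1$, to a projective space. Let $\delta_0$ be the degree of the image cycle. Its Chow form defines a rational map $\chi$ from $Z$ to a projective space.

Choose a dense open set $Z^\circ\subset Z$, lying over the part of $U$ where $(x,y)$ are \'etale coordinates, with the following properties: $\chi$ and the coefficients of $\psi_1,\dots,\psi_k$ are regular on $Z^\circ$; the form $\theta$ does not vanish on $Z^\circ$; and the $x_{a,j}$ are integral over $\cO_{Z^\circ}[\fM]$. Let $Z'\to Z$ be a smooth modification on which $\chi$ is a morphism and $\Delta=Z'\setminus Z^\circ$ is a simple normal crossing divisor. Put
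$$
L_0=\frac1{pk\,\delta_0m_0}\,\chi^*\cO(1).
$$

\begin{lemma}\label{small}
The divisor $L_0$ is nef, and $h(L_0)=O(1/k)$.
\end{lemma}

\begin{proof}
Nefness is clear. We compute the Chow form over $\K$, in the variables $\gamma$ of (\ref{param}). By Lemma \ref{taut}, the coefficients of the chosen powers of the elements of $\fM$ form a projective point of height $O(m_0/k)$. The Chow form is the resultant of $pk$ generic linear combinations of these powers. Its coefficients are thus homogeneous polynomials of degree $pk\delta_0$, defined over $\C$, in the coordinates of that point.
\end{proof}

Let $\cG=\bigoplus\cG_m$ be the integral closure of $\cO_{Z'}[\fM]$ in $G$. It is a finite $\cO_{Z'}[\fM]$-module. So there is an ample divisor $H'$ on $Z'$ such that all the sheaves $\cG_m(H')$ are globally generated. Consequently,
\begin{equation}\label{sub}
c_1(\cG_m)+\rank(\cG_m)H'-c_1(\mathcal S)\quad\text{is pseudoeffective for all }\mathcal S\subset\cG_m^{\vee\vee}.
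\end{equation}
Moreover, in the N\'eron--Severi space of $Z'$,
\begin{equation}\label{hs}
\lim_{m\to\infty}\frac{c_1(\cG_m)}{m\rank\cG_m}=L_0 .
\end{equation}
Indeed, it suffices to check this on very general complete intersection curves of $Z'$, and there it is the Hilbert--Samuel formula.

We shall take
$$
L=\frac{k}{c_0^2\lfloor\log k\rfloor}\,L_0+\eta H',
$$
where we may assume $c_0$ rational, $k$ is large, and then $\eta>0$ is small. This divisor is ample, and $h(L)<\varepsilon$ by Lemma \ref{small}.

\subsection{Leading terms in the normal direction}

We prove Proposition \ref{conormal}\,(a). Put $w_j=y_j-[t^j]\psi(x(t))$, so that $R\otimes_{\C(X)}F=G[w_1,\dots,w_k]$. Let
$$
P=\sum_{d\in\mathbb N^k}P_d\,w^d\ne0
$$
have weight $m$. Then $P_d\in G$ has weight $m(d)=m-\sum jd_j$. Among the $d$ with $P_d\ne0$, consider those for which $|d|=\sum d_j$ is minimal. The \emph{leading exponent} of $P$ is the one of these for which $(d_k,\dots,d_1)$ is lexicographically largest.

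\begin{lemma}\label{lead}
Let $v$ be a prime divisor of $Z'$, with local ring $\cO_v$. Let $P$ be an $\cO_v$-linear combination of global sections of $\cJ_{k,m}$, with leading exponent $d$. Then $P_d\,\theta^{|d|}$ is a section of $\cG_{m(d)}\otimes E^{|d|}$ which is regular at $v$.
\end{lemma}

\begin{proof}
This is clear if $v$ meets $Z^\circ$, so let $v$ be a component of $\Delta$. Choose a vector field $\partial$, logarithmic at $v$, such that $\theta/\theta(\partial)$ generates $E$ at $v$. We must show that $P_d\,\theta(\partial)^{|d|}$ is integral over $\cO_v[\fM]$. By the valuative criterion, it suffices to prove
\begin{equation}\label{goal}
|P_d(\gamma)|\,|\theta(\partial)|^{|d|}\le1
\end{equation}
for every jet $\gamma$ in $Y$, defined over a finite extension $\Bbbk$ of the completion $F_v$, at which the elements of $\fM$ have absolute value at most $1$.

By Lemma \ref{disc}\,(ii), $\gamma$ extends to a disc $\Phi$ in $U_\Bbbk$. We have $|\partial a|\le|a|$ for all $a\in F$. The residue characteristic being zero, $\partial$ extends to $\Bbbk$ with the same property. Let it act on the coefficients of $\Phi$. For $\zeta(t)=\zeta_1t+\dots+\zeta_kt^k$, with all $|\zeta_j|\le1$, put
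$$
\Phi_\zeta(t)=\sum_{i\ge0}\frac{\zeta(t)^i}{i!}\,(\partial^i\Phi)(t).
$$
This converges on the open unit disc and has the same center as $\Phi$. It takes its values in $U$, because the equations of $U$ have complex coefficients. By Lemma \ref{disc}\,(iii), $|P(\Phi_\zeta)(0)|\le1$. Now $P(\Phi_\zeta)(0)$ is a polynomial in the $\zeta_j$, and the residue field is infinite. So all its coefficients have absolute value at most $1$.

On the other hand, $x_{a,j}(\Phi_\zeta)=x_{a,j}(\gamma)+O(\zeta)$ and
$$
w_j(\Phi_\zeta)=\theta(\partial)\zeta_j+(\text{a linear form in }\zeta_1,\dots,\zeta_{j-1})+O(\zeta^2).
$$
By the choice of $d$, the coefficient of $\zeta^d$ is $P_d(\gamma)\theta(\partial)^{|d|}$. This proves (\ref{goal}).
\end{proof}

Let $m$ and $\tau$ be as in Lemma \ref{dem}. Let $\mathcal S$ be the image, on $Z'$, of
$$
H^0\bigl(X,\cJ_{k,m}(-\tau A)\bigr)\otimes\cO(\tau A)\longrightarrow\cJ_{k,m}.
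$$
Then $c_1(\mathcal S)-c_0\varrho_m\tau A$ is pseudoeffective. Filter $\mathcal S$ by the leading exponent. Since $A$ is very ample, Lemma \ref{lead} applies to the local sections of $\mathcal S$. It shows that the $d$-th graded piece embeds in $\cG_{m(d)}^{\vee\vee}\otimes E^{|d|}$.

We have $\sum_d\rank\cG_{m(d)}=\varrho_m$ and $m(d)\le m$, and $L_0$ is nef. So (\ref{sub}) and (\ref{hs}) show that
$$
n_mE+m\varrho_m\bigl(L_0+o(1)\bigr)-c_0\varrho_m\tau A
$$
is pseudoeffective for some integer $n_m\ge0$. Divide by $c_0\varrho_m\tau$ and take $m$ large. The term $o(1)$ is then absorbed by $\eta H'/2$, so $bE+L-A$ is big for some $b\ge0$. We may assume $h(L)<1=h(A)$, and then $b\ne0$. This proves (a).

\subsection{Positivity along the fibers}

We prove Proposition \ref{conormal}\,(b). After a modification of $Z$ which is independent of $k$, the function $1$ and the coefficients of $\psi_1,\dots,\psi_\kappa$ generate an invertible sheaf $\cO(\Pi)$. These functions generate $F$ over $\C(X)$, so $\Pi$ is big on the generic fiber of $Z\to X$.

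Let $v$ be a prime divisor of $Z'$ which dominates $X$. Then $\C(X)\subset\cO_v$. By Lemma \ref{disc}\,(i), the stalk $\cG_v$ contains the restrictions of all the elements of $R$. So the exterior product $\Xi_m$ of the monomials of weight $m$ in the $x_{a,j}$ is a rational section of $\det\cG_m$ which is regular at $v$. We claim that, for $k$ large and then $m$ large,
\begin{equation}\label{vanish}
\operatorname{ord}_v\Xi_m\ge c\,m\,\frac{\log k}k\,\rank(\cG_m)\,\operatorname{ord}_v\Pi,
\end{equation}
where $c>0$ depends only on $p$ and $\kappa$.

Suppose that $\operatorname{ord}_v\Pi>0$. Let $\pi_i\ge0$ be the largest order of a pole along $v$ of a coefficient of $\psi_1,\dots,\psi_i$, with $\pi_0=0$. Choose $i\le\kappa$ with $\pi_i-\pi_{i-1}\ge\operatorname{ord}_v(\Pi)/\kappa$. After a complex linear change of the $x_a$, the coefficient of $\xi_1^i$ in $\psi$ has a pole of order $\pi_i$. Let $\varpi$ be a uniformizer. For $j\le k/i$, the element
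$$
\varphi_j=\varpi^{\pi_{i-1}}\Bigl(y_{ij}-[t^{ij}](\psi_1+\dots+\psi_{i-1})(x(t))\Bigr)
$$
lies in $\cG_v$, where it equals $\varpi^{\pi_{i-1}}[t^{ij}]\sum_{l\ge i}\psi_l(x(t))$.

Order the monomials $\prod x_{a,l}^{e_{a,l}}$ by giving priority to small total degree, then to large $\sum_le_{1,l}$, then to small $\sum_ll^2e_{1,l}$, and break ties lexicographically. The initial monomial of $\varphi_j$ is then $x_{1,j}^i$, and its coefficient has a pole of order $\pi_i-\pi_{i-1}$.

In each monomial of weight $m$, and for each $j\le k/i$, replace $x_{1,j}^i$ by $\varphi_j$ as many times as possible. We obtain elements of $\cG_{m,v}$ whose matrix in the basis of monomials is triangular. The mean number of replacements in a monomial is $(1+o(1))\sum_{j\le k/i}m/(ijpk)$. This proves (\ref{vanish}).

By (\ref{hs}) and (\ref{vanish}), the divisor $L-c'\Pi$ is pseudoeffective on the generic fiber of $Z'\to X$, with $c'>0$ independent of $k$. Hence $L-c_1H$ is big on this fiber, with $c_1>0$ independent of $k$. It becomes big on $Z'$ after adding a large multiple of $A$. Proposition \ref{conormal} is proved.

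\section{Auxiliary curves and proof of Theorem \ref{main}}

\subsection{Siegel's lemma over $\Fb$}

We first show that divisors of small height are positive in all directions but one.

\begin{lemma}\label{corank}
There is a sequence of ample divisors $\Lambda_i$ on modifications of $Z$ such that $h(\Lambda_i)\to0$ and
$$
\Lambda_i^j\cdot H^{N-j}=o\bigl(\Lambda_i^{N-1}\cdot H\bigr),\qquad0\le j\le N-2.
$$
\end{lemma}

\begin{proof}
For an ample divisor $\Lambda$, put $a_j(\Lambda)=\Lambda^j\cdot H^{N-j}$. The ratios $a_j/a_{j-1}$ decrease with $j$, by the Khovanskii--Teissier inequalities. Let $\nu$ be the largest integer for which there is a sequence with
$$
h(\Lambda_i)\to0,\qquad a_\nu(\Lambda_i)/a_{\nu-1}(\Lambda_i)\to\infty .
$$
If there is no such integer, take $\nu=0$ and any sequence with $h(\Lambda_i)\to0$. We have $\nu<N$, since otherwise $\Lambda_i-H$ would be big by Theorem \ref{siu}, whereas $h(H)>0$.

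Suppose that $g=N-\nu\ge2$. For divisors $D_1,\dots,D_g$ on a modification of $Z$, put
$$
\langle D_1\cdots D_g\rangle=\lim_i\frac{\Lambda_i^\nu\cdot D_1\cdots D_g}{a_\nu(\Lambda_i)},
$$
the limit being taken along an ultrafilter. Let $L_l$ be divisors given by Proposition \ref{conormal}, with $h(L_l)\to0$.

We claim that $\langle L_lH^{g-1}\rangle\to0$. If not, we may assume that these numbers exceed some $c>0$. Choose $\lambda_l\to\infty$ with $\lambda_lh(L_l)\to0$, and put $\Lambda'_l=\Lambda_i+\lambda_lL_l$. For a suitable large $i=i(l)$ we have
$$
a_\nu(\Lambda'_l)\le2a_\nu(\Lambda_i),\qquad a_{\nu+1}(\Lambda'_l)\ge c\lambda_l\,a_\nu(\Lambda_i).
$$
This contradicts the maximality of $\nu$. The claim follows, and it implies $\langle L_lAH^{g-2}\rangle\to0$.

Next, for nef divisors $B_1,\dots,B_{N-2}$ on any modification,
$$
A^2\cdot B_1\cdots B_{N-2}\le2\,A\cdot L_l\cdot B_1\cdots B_{N-2}.
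$$
To see this, we may assume that the $B_j$ are very ample and cut out a general surface $S$, on which $\theta$ is nonzero. If the inequality failed, $A-L_l$ would be big on $S$ by Theorem \ref{siu}. Then $E$ would be big on $S$ by Proposition \ref{conormal}\,(a), contrary to Theorem \ref{bs}. It follows that $\langle A^2H^{g-2}\rangle=0$.

Now intersect the big divisor of Proposition \ref{conormal}\,(b) with $AH^{g-2}$. We get $c_1\langle AH^{g-1}\rangle\le\langle L_lAH^{g-2}\rangle$, so $\langle AH^{g-1}\rangle=0$. Intersecting it with $H^{g-1}$, we then get $c_1\le\langle L_lH^{g-1}\rangle$, which is absurd. Thus $\nu=N-1$.
\end{proof}

\begin{lemma}\label{big}
Let $\pi\colon\mathcal Y\to W$ be a flat projective morphism of relative dimension $e$ from a variety to an alteration of $Z$. Let $\xi$ be a relatively ample divisor with $h(\pi_*\xi^{e+1})>0$. Then $\xi+\Lambda_i$ is big, on a modification of $\mathcal Y$, for infinitely many $i$.
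\end{lemma}

\begin{proof}
For a divisor $M$ on $W$, let $\beta(M)$ be the limit along an ultrafilter of $(M\cdot\Lambda_i^{N-1})/(H\cdot\Lambda_i^{N-1})$, both products being computed on a modification of $W$. We first prove the lemma with $\beta$ in place of $h$.

Choose $Q$ ample on $W$ with $\xi+Q$ ample. Put $d=N+e$, and expand
$$
(\xi+Q+\Lambda_i)^d-d\,(\xi+Q+\Lambda_i)^{d-1}\cdot Q
$$
in powers of $\Lambda_i$. The term in $\Lambda_i^N$ is nonnegative. Since $d\binom{d-1}{N-1}=(e+1)\binom d{N-1}$, the term in $\Lambda_i^{N-1}$ is $\binom d{N-1}\Lambda_i^{N-1}\cdot\pi_*\xi^{e+1}$. For $j\le N-2$, the term in $\Lambda_i^j$ is $O(\Lambda_i^j\cdot H^{N-j})$. To see this, take a generically finite rational map $\mathcal Y\dashrightarrow W\times\PP^e$ over $W$, and bound $\xi+Q$ and $Q$ by a multiple of the big and nef divisor $H+\cO(1)$. By Lemma \ref{corank} the sum is positive for infinitely many $i$, and Theorem \ref{siu} applies.

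For $e=0$, this shows that $\beta(M)>0$ implies $h(M)\ge0$. Hence the linear form $h$ is a positive multiple of $\beta$, and the lemma follows.
\end{proof}

The proof also shows that, on each alteration, $h$ is a limit of positive multiples of degrees on curves which move in covering families.

\begin{proposition}\label{siegel}
Let $\cV$ be a nonzero vector bundle over $\Fb$, and let $\sigma\in\mathbb R$.
\begin{itemize}
\item[(i)] If $\mu(\cV)>\sigma$, then $\cV$ contains a line of degree greater than $\sigma$.
\item[(ii)] If every nonzero quotient of $\cV$ has slope greater than $\sigma$, then such lines span $\cV$ over $\Fb$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $\xi=\cO(1)$ on the bundle $P(\cV)$ of lines of $\cV$. For a subvariety $V$ of dimension $e$ of its generic fiber, with flat model $\pi$, put
$$
\bar h(V)=\frac{h(\pi_*\xi^{e+1})}{(e+1)\deg V}.
$$
The whole fiber has $\bar h=-\mu(\cV)$, and a line $\ell$ has $\bar h=-\deg\ell$.

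Let $e\ge1$ and $\eta>0$. Choose a rational number $c$ with $\bar h(V)-\eta<c\,h(H)<\bar h(V)$. By Lemma \ref{big}, some multiple of $\xi-cH+\Lambda_i$ has a nonzero section on a model of $V$, with $h(\Lambda_i)<\eta$. Intersect the divisor of this section with $\xi^e$. The vertical components contribute nonnegatively, so some horizontal component $V'$ has $\bar h(V')\le\bar h(V)+2\eta$. Repeat this until $e=0$.

(ii) By (i) there is a line $\ell_1$ of degree $d_1>\sigma$. By induction on the rank, $\cV/\ell_1$ is spanned by lines $\ell_2$ of degree $d_2>\sigma$. Let $\mathcal W$ be the inverse image of such a line. It suffices to find a line $\ell\ne\ell_1$ in $\mathcal W$ of degree greater than $\sigma$. If $d_1<d_2$, this follows from (i).

Otherwise, choose a morphism $\varphi\colon\mathcal W\to\cO(Q_0)$ which is nonzero on $\ell_1$, and let $Q_1$ be the zero divisor of $\varphi|_{\ell_1}$. Let $\eta>0$. There is an effective divisor $Q$ with
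$$
d_1-d_2+3\eta<h(Q)<d_1-d_2+4\eta,\qquad h(Q\wedge Q_1)<\eta,
$$
where the minimum $Q\wedge Q_1$ is taken on a model which separates the two divisors. Indeed, take equal multiples $Q^{(j)}$ of many general members of a very ample linear system. No $N+1$ of them meet, so $\sum_jQ^{(j)}\wedge Q_1\le NQ_1$.

On an alteration where $Q$ is integral, let $\mathcal W'$ be the subbundle of $\mathcal W\oplus\cO(Q_0-Q)$ defined by the graph of $\varphi$. Then
$$
\mu(\mathcal W')\ge\tfrac12\bigl(d_1+d_2-h(Q)\bigr)>d_2-2\eta .
$$
The degree of $\ell_1$ in $\mathcal W'$ is $d_1-h(Q)+h(Q\wedge Q_1)$, which is less than $\mu(\mathcal W')$. By (i), $\mathcal W'$ contains a line $\ell\ne\ell_1$ of degree greater than $d_2-2\eta$. Its degree in $\mathcal W$ is at least as large.
\end{proof}

\subsection{A curve of small height through the generic point}

Let $W$ be an alteration of $Z$, and let $B$ be a very ample divisor on $W$. Embed $W$ in $\PP^{2N+1}$ by a subsystem of $|B|$. The generic point of $W$ defines a point $o\in W(\Fb)$ of height $h(B)>0$.

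\begin{proposition}\label{curve}
There is a constant $C$, depending only on $N$, with the following property. For every large integer $d$ there are forms $s_1,\dots,s_{N-1}$ over $\Fb$ such that:
\begin{itemize}
\item[(i)] $\deg s_i\le Cd$ and $\hgt(s_i)\le C\,h(B)$;
\item[(ii)] the $s_i$ vanish at $o$, and their differentials on $W$ at $o$ are independent;
\item[(iii)] the component $\Gamma$ through $o$ of $W\cap\{s_1=\dots=s_{N-1}=0\}$ satisfies $\hgt(\Gamma)\le C\,h(B)/d$.
\end{itemize}
\end{proposition}

\begin{proof}
In this proof the implied constants depend only on $N$, and $d$ is large with respect to $(W,B)$. Suppose that we have $s_1,\dots,s_j$ satisfying (ii), with $0\le j\le N-2$. Let $Y_j$ be the component through $o$ of their zero set in $W$. Put $e=N-j$ and
$$
t_j=\frac{h(B)}{d^{\,e-1}\deg Y_j}.
$$
The induction hypothesis is
$$
\deg s_i=O(d),\quad\hgt(s_i)=O(t_j)\quad(i\le j),\qquad\hgt(Y_j)=O\bigl(h(B)/d^{\,e}\bigr).
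$$
It holds for $Y_0=W$. It suffices to find $s_{j+1}$, of degree $O(d)$ and height $O(t_j)$, which vanishes to order exactly one on $Y_j$ at $o$. Indeed, then $t_j=O(t_{j+1})$, and (\ref{bezout}) gives the required bound for $\hgt(Y_{j+1})$.

\smallskip
\emph{A first form.} By Theorem \ref{cp}, for some $\nu=O(d)$ there are at least $d^{\,e}\deg Y_j/N!$ monomials of degree $\nu$ which are independent on $Y_j$. In the trivial bundle which they span, the kernel of the evaluation at $o$ has degree at least $-\nu h(B)$. By Proposition \ref{siegel}\,(i), there is a form $s$ of degree $\nu$ and height $O(t_j)$ which vanishes at $o$ but not on $Y_j$. Let $\mu\ge1$ be its order on $Y_j$ at $o$.

\smallskip
\emph{Reduction to bounded order.} For $\eta>0$ small, consider on $W_{\Fb}$ the divisor
$$
\Delta=(1-\eta)\sum_{i\le j}\dv s_i+\frac{N+1}\mu\dv s .
$$
Complete $s_1,\dots,s_j$ to a system of coordinates at $o$. Give weight $\mu$ to the $s_i$ and weight $1$ to the other coordinates. This valuation has log discrepancy $j\mu+e$, and its value on $\Delta$ is at least $(1-\eta)j\mu+N+1$. So $\mathcal I(\Delta)$ vanishes at $o$.

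By the restriction theorem \cite[9.5.1]{Laz}, near $o$ the ideal $\mathcal I(\Delta)\cO_{Y_j}$ contains the multiplier ideal of $\frac{N+1}\mu\dv s|_{Y_j}$. Restricting further to a general smooth curve through $o$, we see that it contains an element of order at most $N+1$.

Let $\nu'=\sum\deg s_i+(N+1)(\nu+1)$. By Nadel vanishing \cite[9.4.26]{Laz}, the space
$$
\cV=H^0\bigl(W_{\Fb},\cO(K_W+\nu'B)\otimes\mathcal I(\Delta)\bigr)
$$
generates the corresponding sheaf. We regard $\cV$ as a subbundle of a trivial bundle over $\Fb$. On a sufficiently high alteration $W'$, the forms $s_i$ and $s$ are sections on $W\times W'$ of multiples of $B$, twisted by globally generated line bundles $M_i$ and $M$ on $W'$, with $h(M_i)=\hgt(s_i)$ and $h(M)=\hgt(s)$. Apply Theorem \ref{pos} to $\cL=\nu'B+\sum M_i+(N+1)M$. It shows that every nonzero quotient of $\cV$ has slope at least $-O(t_j)$.

By Proposition \ref{siegel}\,(ii), $\cV$ is spanned by vectors of height $O(t_j)$. One of them has order between $1$ and $N+1$ on $Y_j$ at $o$. Multiply it by a nonzero section of $bB-K_W$ defined over $\C$, with $b$ fixed; such a section does not vanish at $o$. We get a form $s'$ of degree $O(d)$ and height $O(t_j)$, with the same order.

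\smallskip
\emph{Reduction to order one.} Fix $N+1$ equations of $W$, defined over $\C$, which are transversal at $o$. Consider the maximal minors of the Jacobian matrix of these equations, of $s_1,\dots,s_j$ and of $s'$. They are derivatives of $s'$ along vector fields which are tangent to the cone over $Y_j$ and span its tangent space above $o$. They have degree $O(d)$ and height $O(t_j)$. If the order of $s'$ exceeds one, one of them has order one less. After at most $N$ such steps we obtain $s_{j+1}$.
\end{proof}

The normalization of $\Gamma$, marked at $o$, is a stable map to $W$. By the properness of the space of stable maps, it extends over some alteration $W'$ to a family of stable maps
$$
\pi\colon S\to W',\qquad\operatorname{ev}\colon S\to W,
$$
with a marked section $O\subset S$. For divisors $M$ and $M'$ on $S$, put
$$
(M,M')=h\bigl(\pi_*(M\cdot M')\bigr).
$$
This pairing is nonnegative on nef divisors. We have $(B,B)=\hgt(\Gamma)$, and $(M,O)=h(M)$ if $M$ comes from $W$.

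\begin{lemma}\label{self}
There is an integer $C_1\ge1$, depending only on $N$, such that for $d$ large
$$
(B,B)\le C_1h(B)/d,\qquad-(O,O)\le C_1d\,h(B).
$$
\end{lemma}

\begin{proof}
Only the second inequality is new. With $M_i$ as above, put
$$
\mathcal K=K_W+\sum_i\bigl((\deg s_i)B+M_i\bigr)
$$
on $W'$, so that $h(\mathcal K)=O(d\,h(B))$. The value of $ds_1\wedge\dots\wedge ds_{N-1}$ at $o$ is a nonzero morphism $\cO(-\mathcal K)\to T_W$ whose image is tangent to $\Gamma$. We may assume that its saturation is a subbundle $\cO(J-\mathcal K)$, with $J$ effective. Since $\Omega_W(2B)$ is globally generated, $h(J)\le h(\mathcal K)+2h(B)$.

The differential of $\operatorname{ev}$ maps the normal bundle of $O$ to $\cO(J-\mathcal K)$. We claim that its zero divisor is at most $2J$. This gives $-(O,O)\le h(\mathcal K)+h(J)$, as required.

Work over the completed local ring of a prime divisor of $W'$, and let $\epsilon$ be a local equation of $J$. In \'etale coordinates of $W$ centered at $o$, the $s_i$ are power series with integral coefficients. The largest maximal minor of their Jacobian at $o$ has absolute value $|\epsilon|$. By Hensel's lemma, $\Gamma$ contains the graph of an analytic map on the open disc of radius $|\epsilon|^2$ in the remaining coordinate. This graph passes through $o$ and lies in the residue class of $o$ in $W$.

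This open disc contains no vertex of the dual graph of the special fiber of $S$. Indeed, such vertices would be rational components, contracted by $\operatorname{ev}$, and forming a tree attached to the rest of the fiber at one point. Since there is only one marked point, a leaf of this tree would be unstable. The disc is therefore contained in the residue disc of $O$, and the Schwarz lemma gives the claim.
\end{proof}

\subsection{Bogomolov's theorem along the image of $f$}

\begin{proposition}\label{bog}
Let $W$ be an alteration of $Z$, and let $E\subset\Omega_W$ be an invertible subsheaf which is generically spanned by $\theta$. Let $P$ and $L$ be ample divisors on $W$ such that $E+L-P$ is big. Then $h(P)\le33\,C_1^2\,h(L)$.
\end{proposition}

\begin{proof}
Put $\lambda=33C_1^2$ and suppose that $\lambda h(L)\le h(P)$. Choose an integer $q$ such that $qL$ is integral and $B=q(P+\lambda L)$ is very ample. Then $h(B)\le2q\,h(P)$. Construct $\Gamma$ and $S$ as above, and put
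$$
a=\frac1{4C_1qd},\qquad\cL=P-2L+aO .
$$

\smallskip
\emph{Construction of a section.} Since $P$ and $L$ are nef, we have
$$
(P,L)\le\frac{(B,B)}{2\lambda q^2},\qquad(L,B)\le\frac{(B,B)}{\lambda q}.
$$
By Lemma \ref{self},
$$
\begin{aligned}
(\cL,\cL)&\ge-4(P,L)+a\,h(P)+a^2(O,O)\ge\frac{h(P)}{qd}\Bigl(\frac1{8C_1}-\frac{4C_1}\lambda\Bigr)>0,\\
(\cL,B)&\ge a\,h(B)-2(L,B)\ge\frac{h(B)}{qd}\Bigl(\frac1{4C_1}-\frac{2C_1}\lambda\Bigr)>0 .
\end{aligned}
$$
By the observation following Lemma \ref{big}, $\cL^2$ and $\cL\cdot B$ are positive on the surface lying over a suitable general curve of $W'$. So $\cL$ is big on this surface, and it has positive degree on $\Gamma$. Since $\deg_\Gamma L\ge1/q>a$, we get
$$
\deg_\Gamma E\ge\deg_\Gamma(P-L)>0 .
$$
It follows that $\theta$ does not vanish identically on $\Gamma$. Indeed, $\operatorname{ev}$ is dominant, so $\operatorname{ev}^*\theta\ne0$. If this form vanished on the general fiber of $\pi$, then $E$ would embed in the conormal bundle of this fiber, which is trivial.

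For $j$ large and divisible, $R^1\pi_*\cO(j\cL)$ is a torsion sheaf, and the Riemann--Roch theorem gives
$$
h\bigl(\det R\pi_*\cO(j\cL)\bigr)=\tfrac12j^2(\cL,\cL)+O(j)>0 .
$$
Represent $R\pi_*\cO(j\cL)$ by a two-term complex of vector bundles. Its kernel is a vector bundle over $\Fb$ of positive degree. By Proposition \ref{siegel}\,(i), after enlarging $W'$, there are a line bundle $\mathcal N$ on $W'$ and a nonzero morphism
$$
\sigma\colon\mathcal N\longrightarrow\pi_*\cO(j\cL)\subset\pi_*\cO(jE+jaO),\qquad\text{with }h(\mathcal N)>0 .
$$

\smallskip
\emph{A metric on $\mathcal N$.} Let $u$ be a local holomorphic frame of $\mathcal N$. Since $E\subset\Omega_W$, the root $\vartheta=\sigma(u)^{1/j}$ is a multivalued one-form on the total space $S$. For $w$ in a dense Zariski open subset of $W'$, put
$$
\|u(w)\|^{2/j}=\int_{\pi^{-1}(w)}i\,\vartheta\wedge\overline\vartheta>0 .
$$
Let $\omega$ be a K\"ahler form on $W$, and let $s_O$ be the canonical section of $\cO(O)$. With respect to smooth metrics, the integrand is at most a constant times $|u|^{2/j}|s_O|^{-2a}\operatorname{ev}^*\omega$. Since $a<1$ and $\pi$ is smooth along $O$, the metric $\|\cdot\|$ is bounded above by a smooth metric on $\mathcal N$.

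Let $\tilde g$ be a local lift of $g_\iota$ to $W'$, near a general point of $\C^p$. We claim that $\log\|u\|\circ\tilde g$ is plurisubharmonic. Restrict $\tilde g$ to a small disc with coordinate $z$, and pull back $S$ to this disc. Choose coordinates $(z,t)$ in which $O=\{t=0\}$.

The restriction of $\operatorname{ev}$ to $O$ is a lift of $g_\iota$, and $g_\iota^*\theta=0$. So a local generator of $E$ pulls back to a form $\alpha\,dt+t\alpha'\,dz$, with $\alpha$ and $\alpha'$ holomorphic. Hence
$$
|\vartheta|\le C\,|t|^{-a}\bigl(|dt|+|t|\,|dz|\bigr).
$$
As $a<1$, the form $\vartheta$ is holomorphic on the normalized cyclic cover on which it becomes single valued. We are near a general point, so this cover is a smooth family of compact curves over the disc. On it,
$$
i\partial\overline\partial\bigl(i\,\vartheta\wedge\overline\vartheta\bigr)=d\vartheta\wedge\overline{d\vartheta}\ge0 .
$$
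Integrating along the fibers, we find that $\|u\|^{2/j}$ is subharmonic in $z$. This remains true after multiplying $u$ by any invertible holomorphic function of $z$. So $\log\|u\|$ is subharmonic, which proves the claim.

\smallskip
\emph{Conclusion.} Take the product of these metrics over the sheets of $W'$. We get a metric on $\operatorname{Norm}\mathcal N$, over a model of $F$, which is $e^\phi$ times a smooth metric of curvature form $\Theta$, with $\phi$ bounded above. For almost all $\iota$, the claim gives $dd^c(\phi\circ g_\iota)\ge g_\iota^*\Theta$ outside a proper analytic subset of $\C^p$.

This inequality extends to $\C^p$, because $\phi$ is bounded above and the indeterminacy locus of $g_\iota$ has codimension at least two. By Jensen's formula, $T_{g_\iota,\operatorname{Norm}\mathcal N}(r)$ is bounded above. Hence $h(\mathcal N)\le0$, a contradiction.
\end{proof}

\subsection{End of the proof}

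Let $Z'$, $\Delta$, $E$, $L$ and $b$ be given by Proposition \ref{conormal}, with $\varepsilon=1/(33C_1^2)$. Since bigness is an open condition, the divisor
$$
b(E-\Delta/l)+L-(A+\eta L)
$$
is big for $l$ large and $\eta>0$ small. By Kawamata's covering lemma \cite[4.1.12]{Laz}, there is a finite cover $W\to Z'$, with $W$ smooth, on which $\Delta=l\Delta'$ for a simple normal crossing divisor $\Delta'$. The pull-back of $E$ is contained in $\Omega_W(\log\Delta')$, so $E(-\Delta')\subset\Omega_W$.

Apply Proposition \ref{bog} to this subsheaf and to the ample divisors $(A+\eta L)/b$ and $L/b$. We get
$$
1=h(A)\le33\,C_1^2\,h(L)<1 .
$$
This contradiction proves Theorem \ref{main}\,(i).

Finally, let $f\colon\C^{n-1}\to X\setminus D$ be holomorphic of maximal rank, with image not contained in $\Sigma$. The map $z\mapsto f(e^{z_1},\dots,e^{z_{n-1}})$ has the same properties. By (i), its characteristic function is $O(\log r)$, so it is rational. But a rational map which is periodic in each variable is constant. This proves (ii), and completes the proof of Theorems \ref{main} and \ref{proj}.

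\begin{remark}
The hypothesis that $X\setminus D$ is affine was used only to construct the set $\fM$. For a general pair, the proof would go through given finite sets of twisted jet differentials of order $k$ which satisfy the analogue of Lemma \ref{disc}\,(i) and (ii), and whose ratio of twist to weight is $o((\log k)/k)$. We do not know whether such sets exist when $X\setminus D$ contains complete rational curves.
\end{remark}

\end{document}
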